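# Tight Time–Redundancy Trade-offs for Permutations and for Rank/Select over Every Alphabet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cell-probe complexity of storing a permutation $\pi$ of $[n]$ with queries $\pi(x)$ and $\pi^{-1}(y)$. With $\log n!+r$ bits and cells of $w\ge\log n$ bits, it is
$$\Theta\Big(1+\frac{\log n}{r/n+\log w}\Big)\qquad\text{for every } r\ge 2\log n .$$
Both bounds are new. The lower bound closes the quadratic gap left by Golynski (2009). The upper bound reduces the redundancy achievable with $O(\log n/\log\log n)$ probes from $n/\log^{2-o(1)}n$ bits to $(1+o(1))\log n$ bits.

We also determine the optimal time for access, rank and select on strings, for every alphabet size $\sigma\le n$ and every redundancy between $n$ and $n\log\sigma$. In particular, multiary wavelet trees are optimal. This answers an open question of Belazzougui and Navarro.

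## 1. Introduction

Liang and Zhou [LZ25] obtained optimal time–redundancy trade-offs for rank and select on sparse bit vectors. They note that the trade-off over arbitrary alphabets is not understood. The main obstacle is a more basic problem: storing a permutation once so that it can be evaluated quickly in both directions.

**Model.** Logarithms are base 2. A data structure encodes each input in $s$ bits, cut into cells of $w$ bits; the last cell may be shorter. Queries probe cells adaptively, and computation is free. The *redundancy* $r$ is $s$ minus the logarithm of the number of inputs. Queries are deterministic and costs are worst-case unless stated otherwise.

For a string $X\in[\sigma]^n$, access$(i)$ returns $X[i]$, select$(c,j)$ returns the position of the $j$-th occurrence of $c$, and rank$(c,i)$ counts the occurrences of $c$ in $X[1..i]$.

### 1.1 Previous results

**Permutations.** Munro, Raman, Raman and Rao [MRRR12] gave two structures.

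- Cycle shortcuts, which go back to Hellman, give redundancy $O(n\log n/k)$, forward time $O(1)$ and inverse time $O(k)$, for $1\le k\le\log n$.
- Beneš networks give redundancy $O(n(\log\log n)^5/\log^2 n)$ and time $O(\log n/\log\log n)$.

For $w=\log n$ and query times $t,t'\le\frac1{16}\log n/\log\log n$, Golynski [Gol09] proved $r=\Omega(n\log n/(tt'))$. This matches the shortcut structure only if one of the two times is constant. For forward queries alone, Alekseev et al. [AGM+25] proved that $(\log n)^{1/2-\varepsilon}$ probes force $r=n^{\Omega(1)}$.

**Strings.** Multiary wavelet trees [GGV03, FMMN07, BN15] support all three queries in time $O(1+\log\sigma/\log w)$ with redundancy $o(n)$. Structures built on permutations [GMR06, GOR10, BN15] are faster but use more space. The complexity of rank alone, in space $O(n\log\sigma)$, is known [BN15].

For access time $t$ and select time $t'$, the best lower bound was $r=\Omega(n\log^2\sigma/(wtt'))$ [Gol09]. Belazzougui and Navarro [BN15, §6] asked whether both times can be constant with $r=o(n\log\sigma)$ when $\omega(\log w)=\log\sigma=o(w)$.

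Tight bounds for both problems were known in the restricted model where the input is a black box accompanied by an index [Yao90, GOR10]. Our lower bounds allow arbitrary encodings.

### 1.2 New results

**Theorem 1 (lower bound).** Let $\mathcal F$ be any nonempty set of permutations of $[n]$, stored in $s=\log|\mathcal F|+r$ bits. Suppose queries in one direction take at most $t$ probes and queries in the other take at most $t'$, where $1\le t\le t'$. Then
$$r\ \ge\ \frac{s-6\,t\,n\log(w+2)}{15\,t'} .$$

In particular, if both directions take at most $t$ probes, then
$$t\ \ge\ \frac{s}{15r+6n\log(w+2)}. \tag{1}$$

**Theorem 2 (upper bound).** For $w\ge\log n$, permutations of $[n]$ can be stored in $\log n!+(1+o(1))\log n$ bits so that both queries take $O(1+\log n/\log w)$ probes.

These yield the following characterizations for all sufficiently large $n$.

**Theorem 3 (permutations).** For $w\ge\log n$ and $r\ge2\log n$, the optimal number of probes for supporting $\pi$ and $\pi^{-1}$ in $\log n!+r$ bits is
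$$\Theta\Big(1+\frac{\log n}{r/n+\log w}\Big).$$

**Theorem 4 (strings).** Let $2\le\sigma\le n$, $\log n\le w\le\sqrt n$ and $n\le r\le n\log\sigma$. With $n\log\sigma+r$ bits, the optimal number of probes for supporting access and select is
$$\Theta\Big(1+\frac{\log\sigma}{r/n+\log w}\Big).$$
For supporting access, select and rank, it is
$$\Theta\Big(\frac{\log\sigma}{r/n+\log w}+\log\Big(2+\frac{\log\sigma}{\log w}\Big)\Big).$$

The new part of Theorem 4 is the access/select lower bound. Its upper bounds combine known constructions and hold on the word RAM.

The lower bound also holds for $r<n$, so multiary wavelet trees are optimal. Moreover, constant-time access and select with redundancy $o(n\log\sigma)$ are possible if and only if $\sigma=w^{O(1)}$. The answer to the question of [BN15] is therefore no.

The table compares the bounds for $w=\Theta(\log n)$, up to constant factors.

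| Quantity | Before | Now |
|---|---|---|
| Permutation redundancy with $t\le\frac{\log n}{16\log\log n}$ probes | between $\frac{n\log n}{t^2}$ and $\frac{n\log n}{t}$ | $\frac{n\log n}{t}$ |
| Permutation probes with $r=n$ | between $\sqrt{\log n}$ and $\frac{\log n}{\log\log n}$ | $\frac{\log n}{\log\log n}$ |
| Permutation redundancy with $O(\frac{\log n}{\log\log n})$ probes | at most $n/\log^{2-o(1)}n$ | at most $\log n$ |
| Access/select probes with $r=n$ | between $1+\frac{\log\sigma}{\sqrt{\log n}}$ and $1+\frac{\log\sigma}{\log\log n}$ | $1+\frac{\log\sigma}{\log\log n}$ |

## 2. The lower bound

Golynski's idea is to erase cells and then repair the damaged pairs $(x,\pi(x))$. A pair whose two queries are blocked at the same cell is cheap to repair. A pair blocked at two different cells is expensive, and this limits the erased fraction to about $1/(tt')$.

We erase a fraction of about $1/t'$ and discard the damaged pairs. The surviving pairs still carry much entropy. If $r$ is small, the erasure leaves the remaining cells nearly independent. We can then bound that entropy by hiding one more cell at a time, so only the cheap case arises.

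### 2.1 Setup

By symmetry, assume forward queries take at most $t$ probes. Let $\pi$ be uniform in $\mathcal F$ and let $D$ be its encoding. For a set $A$ of cells, write $D_A$ for their contents, $\|A\|$ for their total length in bits, and $\bar A$ for the complement. Since $D$ and $\pi$ determine each other,
$$H(\pi\mid D_{\bar A})=H(D_A\mid D_{\bar A})\ge (s-r)-\|\bar A\|=\|A\|-r. \tag{2}$$

Independently of $\pi$, put each cell independently into $R$ with probability $p$, into $T$ with probability $q$, and into $V$ otherwise. Every entropy below is computed for a fixed partition $(R,T,V)$, and $\mathbb E$ averages over the remaining randomness. Write
$$W_c=D_{\bar R\setminus\{c\}} .$$

The first lemma uses the principle that discarding a few coordinates turns small total correlation into small dual total correlation. Austin [Aus18] uses this principle in ergodic theory.

**Lemma 5.** Suppose that, for each partition, $M$ is a function of $D_{\bar R}$. Then
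$$\mathbb E\,H(M\mid D_V)\le \frac qp\,r+\mathbb E\sum_{c\in T}H(M\mid W_c).$$

*Proof.* The number $e_c=H(D_c\mid W_c)$ depends only on $R\setminus\{c\}$. It is therefore independent of which part contains $c$. By subadditivity and (2),
$$\mathbb E\sum_{c\in T}e_c=\frac qp\,\mathbb E\sum_{c\in R}e_c\ge\frac qp\,\mathbb E\,H(D_R\mid D_{\bar R})\ge qs-\frac qp\,r .$$
For $c\in T$, the variable $M$ is a function of $(W_c,D_c)$, so $H(D_c\mid W_c,M)=e_c-H(M\mid W_c)$. The chain rule, and the fact that conditioning reduces entropy, give
$$\begin{aligned}
H(M\mid D_V)&=H(D_T\mid D_V)-H(D_T\mid D_V,M)\\
&\le\|T\|-\sum_{c\in T}H(D_c\mid W_c,M)\\
&=\|T\|-\sum_{c\in T}e_c+\sum_{c\in T}H(M\mid W_c).
\end{aligned}$$
Take expectations and use $\mathbb E\|T\|=qs$. ∎

From now on let $p=q=1/(5t')$. Let $P(x)$ be the set of cells probed by the forward query on $x$. Let $Q(x)$ be the set probed by the inverse query on $\pi(x)$. Define the partial matching
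$$M=\{(x,\pi(x)):\ P(x)\cap T\ne\emptyset,\ \ (P(x)\cup Q(x))\cap R=\emptyset\}.$$
It is a function of $D_{\bar R}$, because we can simulate every query that avoids $R$.

### 2.2 The matching has high entropy

The next lemma is a Shearer-type inequality for adaptively chosen sets.

**Lemma 6.** $\mathbb E\,H(M\mid D_V)\ge(ps-r)/2$.

*Proof.* Fix $T$. Define the nonnegative random variables
$$\ell_x=-\log\Pr[\pi(x)\mid D_{\bar T},\pi(1),\dots,\pi(x-1)],$$
where the conditional probability is evaluated at the actual outcome. They do not depend on $R$, and $\mathbb E_\pi\sum_x\ell_x=H(\pi\mid D_{\bar T})$. If $P(x)$ avoids $T$, then the value of $D_{\bar T}$ determines $\pi(x)$, so $\ell_x=0$.

Given $D_{\bar T}$ and $M$, guess $\pi(1),\dots,\pi(n)$ in order. If $x$ is matched in $M$, copy its partner. Otherwise sample from the conditional distribution above, aborting if the earlier guesses are impossible. This procedure outputs the true $\pi$ with probability $2^{-\sum_{x\text{ unmatched}}\ell_x}$. By Gibbs' inequality,
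$$H(\pi\mid D_{\bar T},M)\le\mathbb E_\pi\sum_{x\text{ unmatched}}\ell_x .$$

Given $T$ and $\pi$, each cell outside $T$ lies in $R$ with probability $p/(1-p)\le1/(4t')$. Since $|P(x)\cup Q(x)|\le2t'$, any $x$ with $\ell_x>0$ is unmatched with probability at most $1/2$. Thus
$$\mathbb E_R\,H(\pi\mid D_{\bar T},M)\le\tfrac12H(\pi\mid D_{\bar T}).$$
Finally, $V\subseteq\bar T$ gives
$$H(M\mid D_V)\ge H(M\mid D_{\bar T})=H(\pi\mid D_{\bar T})-H(\pi\mid D_{\bar T},M).$$
Average over the partition and apply (2). ∎

### 2.3 Hiding one cell hides little of the matching

**Lemma 7.** $\mathbb E\sum_{c\in T}H(M\mid W_c)\le3ptn\log(w+2)$.

*Proof.* Fix the partition and $c\in T$. Using $W_c$, run all $2n$ queries, stopping a run when it requests a cell of $R\cup\{c\}$. Define two sets, both determined by $W_c$:

- $A_c$ is the set of $x$ whose forward run stops at $c$.
- $B_c$ is the set of $y$ whose inverse run stops at $c$, excluding any $y$ output by a forward run that uses only cells of $V$.

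Consider $(x,y)\in M$. Its forward run either finishes or has $x\in A_c$. Its inverse run either finishes or has $y\in B_c$; the exclusion does not apply, because $P(x)$ meets $T$.

The pairs of $M$ for which both runs finish are determined by $W_c$. The remaining pairs are determined by the following data:

- for each $x\in A_c$, its partner in $B_c$, or the flag "matched outside $B_c$", or the flag "unmatched";
- for each $y\in B_c$, whether it is matched outside $A_c$.

Indeed, when a partner lies outside these sets, its run finishes and identifies the pair.

Put $N_c=|A_c|+|B_c|$. Given $W_c$, the matching has at most $(N_c+2)^{N_c}$ possible values. It also has at most $2^w$ values, since $D_c$ then determines it. Considering the cases $N_c\le w$ and $N_c>w$ separately, we get
$$H(M\mid W_c)\le\mathbb E_\pi\min\{w,\ N_c\log(N_c+2)\}\le\log(w+2)\,\mathbb E_\pi N_c. \tag{3}$$

It remains to show that $\mathbb E\sum_{c\in T}N_c\le3ptn$. Fix $\pi$ and $x$, and put $y=\pi(x)$. The expected contribution of $x$ to the sets $A_c$ is at most $\mathbb E|P(x)\cap T|\le pt$.

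If $y\in B_c$, then $c\in Q(x)\cap T$ and $P(x)$ meets $R\cup T$. The cells $c\in Q(x)\cap P(x)$ contribute at most $pt$ in total. By independence, each $c\in Q(x)\setminus P(x)$ contributes at most $p\cdot2pt$, for a total of at most $2p^2tt'\le pt$. Summing over $x$ proves the lemma. ∎

**Proof of Theorem 1.** Lemmas 5–7 give
$$\frac{ps-r}2\le r+3ptn\log(w+2).$$
Hence $r\ge\frac p3\big(s-6tn\log(w+2)\big)$, where $p=1/(5t')$. ∎

**Average-case queries.** Let $\mathcal F=S_n$, and let $\tau\ge1$ bound the mean of $|P(x)|+|Q(x)|$ over uniform $\pi$ and $x$. Take $p=1/(2\tau)$ and $q=1-p$, so $V=\emptyset$. Let $M$ contain all pairs whose two queries avoid $R$, and define $B_c$ without the exclusion.

At most $n/2$ pairs are missing in expectation, so $\mathbb E H(M)\ge\log n!-\frac n2\log n$. Also $\mathbb E\sum_{c\in T}N_c\le\tau n$. Lemma 5 and (3) give
$$\log n!-\tfrac n2\log n\le\tau\big(2r+n\log(w+2)\big).$$
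Thus the bound $\Omega(\log n/(r/n+\log w))$ also holds on average. By fixing the coins, it holds for the expected time of zero-error randomized structures.

## 3. The upper bound

We store the control bits of a fixed switching network, and a query traces one wire forwards or backwards. We show that a random network with about $\log n!$ control bits realizes an $n^{-o(1)}$ fraction of all permutations. A short index then selects a translate of the network that realizes the input.

### 3.1 Parameters and the network

Assume $n$ is large. We may assume $w\le n^{1/5}$, since a smaller cell can be read with two probes to larger cells. For a large constant $B$, set
$$b=3\lceil Bw/\log w\rceil .$$

We may also assume $b\mid n$. Otherwise let $v=n\bmod b$, and store the images of the last $v$ points in $\lceil\log(n!/(n-v)!)\rceil$ bits. Every query reads this header, using $O(b\log n/w)=O(\log n/\log w)$ probes. After relabelling the unused values in increasing order, what remains is a permutation of $[n-v]$. This reduction wastes at most one bit.

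Now put
$$g=n/b,\qquad \ell=\lceil144\log n/\log b\rceil,\qquad L=4\ell,\qquad \eta=10^{-4}.$$
Then $L=O(\log n/\log w)$. Since $w\ge\log n$, we can choose $B$ so that
$$3L/b\le\eta,\qquad b,L\le n^{1/4},\qquad b\to\infty. \tag{4}$$

The network has $L$ layers. Layer $i$ first applies a fixed permutation $\omega_i\in S_n$. It then applies $g$ gates, each permuting its own block of $b$ consecutive positions.

Each layer has $\Lambda=\lceil\log(n!)/L\rceil$ control bits, divided as evenly as possible among its gates. A gate therefore has $O(b\log n/L)=O(w)$ control bits. Each gate has a fixed table mapping its control bits to an element of $S_b$.

A *key* $\kappa\in\{0,1\}^{L\Lambda}$ sets all control bits and defines a permutation $\Pi(\kappa)$. If $\kappa$ is stored in memory, both $\Pi(\kappa)$ and its inverse can be evaluated with $O(L)$ probes.

We choose all $\omega_i$ and all table entries independently and uniformly. They will then be fixed once, for all inputs, as part of the query algorithm.

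### 3.2 A return-probability estimate

For $0\le j\le g$, let $\mu_j$ be the following distribution on $S_n$: choose $j$ disjoint $b$-sets uniformly at random, and shuffle each uniformly and independently. Let $p_j=\mu_j^{*L}(\mathrm{id})$ be the probability that $L$ independent samples multiply to the identity.

**Proposition 8.** There is $\Gamma=O(2^\ell)$, with $\Gamma\ge1$, such that for every $j$, writing $u=jb$,
$$p_j\le\Gamma^4\,(n!)^{-u/n}\binom nu^{-\eta}.$$

We use Fourier analysis on symmetric groups, following Diaconis and Shahshahani [DS81]. For a partition $\lambda\vdash m$, let $\chi_\lambda$ be the irreducible character of $S_m$. Its degree $d_\lambda$ is the number of standard tableaux of shape $\lambda$. For a conjugation-invariant distribution $\mu$, put $\hat\mu(\lambda)=\mathbb E_{h\sim\mu}\chi_\lambda(h)/d_\lambda$. We need three published facts.

- **Fourier inversion.** Convolution multiplies the coefficients $\hat\mu(\lambda)$, and $\mu(h)=\frac1{m!}\sum_\lambda d_\lambda\hat\mu(\lambda)\chi_\lambda(h)$. Also $|\chi_\lambda(h)|\le d_\lambda$.
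- **Young's rule** [Sag01]. For $\nu\vdash jb$, the average of $\chi_\nu$ over $(S_b)^j$ equals $K_\nu$. This is the number of semistandard tableaux of shape $\nu$ in which each letter $1,\dots,j$ occurs $b$ times.
- **Liebeck–Shalev** [LS04, Theorem 1.1]. We have $\sum_{\lambda\vdash m}d_\lambda^{-1}=2+O(1/m)$. In particular, this sum is bounded uniformly in $m$.

**Lemma 9.** Let $\gamma=\log b/(48\log n)$. If $\nu\vdash u=jb$ and $1\le j\le g$, then $K_\nu/d_\nu\le2d_\nu^{-\gamma}$.

*Proof.* Write $d=d_\nu$. Describe a tableau $Y$ counted by $K_\nu$ by the numbers $Y_{a,i}$ of occurrences of letter $a$ in row $i$. These arrays are exactly the nonnegative integer solutions of the linear constraints
$$\sum_iY_{a,i}=b,\qquad\sum_aY_{a,i}=\nu_i,\qquad\sum_{a'\le a}Y_{a',i+1}\le\sum_{a'<a}Y_{a',i}. \tag{5}$$
Call a letter *split* if it occurs in at least two rows. Let $z(Y)$ count the pairs $(a,i)$ with $a$ split and $Y_{a,i}>0$. Put $z_0=\log d/(12\log n)$.

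*Tableaux with $z(Y)>z_0$.* The boxes containing $a$ lie in distinct columns. Renumber them $(a-1)b+1,\dots,ab$ in any order that increases along rows. Doing this for every letter gives a standard tableau, from which $Y$ can be recovered. In particular, $K_\nu\le d$.

If $a$ occupies $k\ge2$ rows, the number of ways to renumber it is
$$\frac{b!}{\prod_iY_{a,i}!}\ge\frac{b!}{(b-k+1)!}\ge(b!)^{(k-1)/b}\ge b^{(k-1)/2}\ge b^{k/4}.$$
So $Y$ yields at least $b^{z(Y)/4}$ standard tableaux. At most $d\,b^{-z_0/4}=d^{1-\gamma}$ tableaux can therefore have $z(Y)>z_0$.

*Tableaux with $z(Y)\le z_0$.* Group these by their lists of triples $(a,i,Y_{a,i})$ with $a$ split and $Y_{a,i}>0$. There are at most $(u^2+1)^{z_0}\le n^{3z_0}=d^{1/4}$ groups.

For $Y,Y'$ in the same group, consider $(Y+2Y')/3$. It satisfies (5). It is integral, because $Y$ and $Y'$ agree on split letters and $3\mid b$. It also determines the ordered pair $(Y,Y')$ within the group: an unsplit letter lying in row $i$ of $Y$ and row $i'$ of $Y'$ contributes $b/3$ to row $i$ and $2b/3$ to row $i'$.

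Each group therefore has at most $\sqrt{K_\nu}\le\sqrt d$ members. In total, $K_\nu\le d^{1-\gamma}+d^{3/4}\le2d^{1-\gamma}$. ∎

Let $\alpha_u$ be the distribution that chooses one uniform $u$-subset of $[n]$ and shuffles it uniformly.

**Lemma 10.** There is $\Gamma=O(2^\ell)$, with $\Gamma\ge1$, such that $p_j\le\Gamma^k\alpha_u^{*k}(\mathrm{id})$ for all $u=jb>0$ and $k\in\{2,4\}$. Moreover, $0\le\hat\mu_j(\lambda)\le1$ for all $j$ and $\lambda$.

*Proof.* We have $\hat\mu_0=1$, so let $j\ge1$. Let $\phi$ be the distribution on $S_u$ that partitions $[u]$ uniformly into $b$-sets and shuffles each. By Young's rule, $\hat\phi(\nu)=K_\nu/d_\nu\in[0,1]$. Since $\gamma\ell\ge3$, Lemma 9 gives
$$\sum_\nu d_\nu^2\hat\phi(\nu)^\ell\le2^\ell\sum_\nu d_\nu^{-1}\le\Gamma,$$
where $\Gamma$ is a large absolute constant times $2^\ell$. By Fourier inversion, $\phi^{*\ell}(h)\le\Gamma/u!$ for all $h$.

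Let $\psi$ choose a uniform $u$-subset of $[n]$ and apply $\phi^{*\ell}$ to it. Then $\psi\le\Gamma\alpha_u$ pointwise.

Restricting $\chi_\lambda$ to $S_u$ expresses $\chi_\lambda/d_\lambda$ as a convex combination $\sum_\nu\theta_\nu\chi_\nu/d_\nu$. Hence, using Jensen's inequality for the last step,
$$\hat\mu_j(\lambda)=\sum_\nu\theta_\nu\hat\phi(\nu)\in[0,1],\qquad \hat\psi(\lambda)=\sum_\nu\theta_\nu\hat\phi(\nu)^\ell\ge\hat\mu_j(\lambda)^\ell .$$
As $k\ell\le L$,
$$p_j=\sum_\lambda\frac{d_\lambda^2}{n!}\hat\mu_j(\lambda)^L\le\sum_\lambda\frac{d_\lambda^2}{n!}\hat\psi(\lambda)^k=\psi^{*k}(\mathrm{id})\le\Gamma^k\alpha_u^{*k}(\mathrm{id}).\qquad∎$$

**Lemma 11.** Let $h_1,\dots,h_k$ be independent. Suppose each $h_i$ uniformly chooses disjoint $\beta$-sets covering $u$ points, and shuffles each set uniformly. If $ku\le n$, then
$$\Pr[h_k\cdots h_1=\mathrm{id}]\le(e/\beta)^u\,(e/\beta+ku/n)^{(k-1)u}.$$

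*Proof.* Condition on the chosen sets, and let $U_i$ be their union at step $i$. Suppose the product is the identity and $x\in U_i\setminus\bigcup_{i'>i}U_{i'}$. Then $h_i$ must send $h_{i-1}\cdots h_1(x)$ to $x$. Given the earlier steps, this prescribes the preimage of $x$ under $h_i$.

A uniform shuffle of $\beta$ points meets $a$ such prescriptions with probability at most $(\beta-a)!/\beta!\le(e/\beta)^a$. The conditional probability of the identity is therefore at most $(e/\beta)^{|\bigcup_iU_i|}$.

Now expose the points of $U_1,\dots,U_k$ one at a time. The first $u$ are new. Each later point has been seen before with conditional probability at most $(k-1)u/(n-u)\le ku/n$. It thus contributes an expected factor of at most $e/\beta+ku/n$. ∎

**Proof of Proposition 8.** The case $u=0$ is immediate. Note that $(n!)^{u/n}\le n^u$.

*Case $0<u\le\sqrt n$.* Apply Lemma 11 with $\beta=b$ and $k=L$. By (4), $Lu/n\le1/b$, so
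$$p_j\le(4/b)^{Lu}\le b^{-Lu/2}\le n^{-2u}.$$
This suffices because $\binom nu\le n^u$.

*Case $\sqrt n<u\le n/1000$.* Apply Lemma 11 with $\beta=u$ and $k=4$. Using $1/u\le u/n$ and $343e<1000$,
$$\alpha_u^{*4}(\mathrm{id})\le(e/u)^u(7u/n)^{3u}\le n^{-u}(u/n)^u\le n^{-u}\binom nu^{-1/2}.$$
The last step uses $\binom nu\le(en/u)^u\le(n/u)^{2u}$. Now apply Lemma 10.

*Case $u>n/1000$.* Put $v=n-u$. Uniform shuffles of two $u$-sets $U,U'$ are mutually inverse with probability $|U\cap U'|!/(u!)^2$. Summing over $i=|U'\setminus U|$ gives
$$\alpha_u^{*2}(\mathrm{id})=\sum_{i=0}^{\min(u,v)}\frac{\binom ui\binom vi}{\binom nu}\frac{(u-i)!}{(u!)^2}\le\frac{v!}{n!}\sum_{i\ge0}\frac{v^i}{(i!)^2}\le\frac{v!}{n!}e^{2\sqrt v}.$$
By Lemma 10, it suffices to show
$$v!\,e^{2\sqrt v}\,(n!)^{-v/n}\binom nv^{\eta}\le1 .$$
This holds for $v=0$. Otherwise $b\le v<0.999n$. Use $v!\le e\sqrt v(v/e)^v$, $n!\ge(n/e)^n$ and $\binom nv\le(en/v)^v$. The left side is at most
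$$e\sqrt v\,e^{2\sqrt v}\big((v/n)^{1-\eta}e^\eta\big)^v\le e\sqrt v\,e^{2\sqrt v-0.0008v}.$$
This is below 1 for large $n$, because $v\ge b\to\infty$. ∎

### 3.3 Proof of Theorem 2

**Collision probability of two keys.** Fix keys $\kappa,\kappa'$ that differ at $j_i$ gates of layer $i$. Let $G_i$ and $G_i\Delta_i$ be the permutations applied by the gates of that layer under the two keys. The $\Delta_i$ are independent, and $\Delta_i$ is an independent uniform shuffle of each of the $j_i$ affected blocks.

Put $F_i=\omega_iG_{i-1}\omega_{i-1}\cdots G_1\omega_1$ and $h_i=F_i^{-1}\Delta_iF_i$. Induction on the number of layers gives
$$\Pi(\kappa')=\Pi(\kappa)\,h_L\cdots h_1 .$$
Given all gate tables, the $F_i$ are independent and uniform. Hence the $h_i$ are independent, with $h_i\sim\mu_{j_i}$. By Fourier inversion and Hölder's inequality,
$$\Pr[\Pi(\kappa')=\Pi(\kappa)]=\sum_\lambda\frac{d_\lambda^2}{n!}\prod_{i=1}^L\hat\mu_{j_i}(\lambda)\le\prod_{i=1}^Lp_{j_i}^{1/L}.$$

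**Summing over keys.** Any $j$ gates of a layer have at most $\Lambda j/g+\min(j,g-j)$ control bits in total. Also $2^{\min(j,g-j)}\le\binom gj$. So the number of settings of a layer that differ from a given setting at exactly $j$ gates is at most
$$N_j:=2\binom gj^2(n!)^{j/(gL)} .$$
Since $\binom gj^b\le\binom n{jb}$, Proposition 8 and (4) give
$$p_j^{1/L}\le\Gamma^{4/L}(n!)^{-j/(gL)}\binom gj^{-3}.$$
Thus, for every $\kappa$, the expected number of keys $\kappa'$ with $\Pi(\kappa')=\Pi(\kappa)$ is at most
$$\Big(\sum_{j=0}^gN_jp_j^{1/L}\Big)^L\le\Gamma^4\Big(2\sum_{j=0}^g\binom gj^{-1}\Big)^L\le\Gamma^46^L=:Z .$$
Note that $Z=2^{O(L)}$.

Fix a network with at most $2^{L\Lambda}Z$ colliding ordered pairs of keys, counting equal pairs. By Cauchy–Schwarz, the set $I$ of permutations it realizes has size at least $2^{L\Lambda}/Z\ge n!/Z$.

**Covering all permutations.** Choose $m=\lfloor Z\ln n!\rfloor+1$ independent uniform permutations $\tau_1,\dots,\tau_m$. The expected number of permutations outside $\bigcup_i\tau_iI$ is at most $n!\,e^{-m/Z}<1$. Fix a choice for which these translates cover $S_n$.

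To store $\pi$, store an index $i$ and a key $\kappa$ with $\pi=\tau_i\Pi(\kappa)$. A query reads $i$ and traces one wire, using $O(L)$ probes. The space is
$$L\Lambda+\lceil\log m\rceil\le\log n!+\log n+\log\log n+O(L).$$
Since $L=o(\log n)$, Theorem 2 follows. ∎

## 4. The trade-offs

### 4.1 Proof of Theorem 3

At least one probe is needed, and (1) gives the rest of the lower bound. If $r\le n\log w$, Theorem 2 gives the upper bound. Otherwise use the shortcut structure of [MRRR12] with $k=\lceil Cn\log n/r\rceil$, for a large constant $C$. For large $n$ we have $k\le\log n$, as that structure requires. ∎

### 4.2 Proof of Theorem 4

We use three results of [BN15], numbered as in its arXiv version. The first and third build on the predecessor bounds of Pătraşcu and Thorup.

- **Theorem 2 there.** In space $nw^{O(1)}$, rank requires $\Omega(\log(\log\sigma/\log w))$ probes.
- **Theorem 5 there.** All three queries can be answered in time $O(1+\log\sigma/\log w)$ with $n\log\sigma+o(n)$ bits.
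- **Section 3 and Appendix A there.** For $N$ keys in $[U]$, the index of a predecessor can be found in time $O(\log(2+\log(U/N)/\log w))$, using $O(N\log(2U/N))$ bits.

**Lower bound.** Consider strings consisting of $\lfloor n/\sigma\rfloor$ permutations of $[\sigma]$, followed by a permutation of $[n\bmod\sigma]$. Each defines a permutation of $[n]$ by
$$\pi((j-1)\sigma+i)=(j-1)\sigma+X[(j-1)\sigma+i],\qquad 1\le i\le\sigma .$$
One access query evaluates $\pi$. One select query evaluates its inverse, since $\pi^{-1}((j-1)\sigma+c)=\text{select}(c,j)$.

For every $v$ we have $v!\ge\sigma^ve^{-\sigma}$. This family therefore has at least $\sigma^ne^{-2n}$ members, and the redundancy relative to it is at most $r+3n$. By (1), for every $r\ge0$,
$$t\ge\frac{\log\sigma}{15r/n+45+6\log(w+2)} .$$
Taking the maximum with the rank lower bound gives the lower bound for all three queries.

**Upper bound.** If $r\le n\log w$, use Theorem 5 of [BN15]. Otherwise put $k=\lceil Cn\log\sigma/r\rceil$ for a large constant $C$, so that $k\le\lceil\log\sigma\rceil$ for large $n$. We use the chunk construction of [GMR06].

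Cut $X$ into chunks of length $\sigma$, the last possibly shorter. For each chunk, list its positions sorted by (symbol, position), using $\lceil\log\sigma\rceil$ bits per entry. Each list is a permutation.

On every cycle longer than $k$, mark every $k$-th element and store a pointer to the previous mark. A bit vector with constant-time rank locates these pointers. This takes $O(n+n\log\sigma/k)$ bits and allows inversion in time $O(k)$.

Next, write the number of occurrences of each symbol in each chunk in unary. Do this twice, once ordered by symbol and once ordered by chunk. With constant-time binary rank and select, the two vectors take $O(n)$ bits. Queries work as follows.

- **Select.** The first vector gives the chunk and the rank of the occurrence within it. The second gives its index in that chunk's list. This takes $O(1)$ time.
- **Access.** Invert the list at the given position, then read the symbol from the second vector. This takes $O(k)$ time.
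- **Rank.** Consider the $n$ keys $X[i]\cdot n+i$. The $j$-th smallest key can be found in constant time, as for select. Store every $k$-th key in the predecessor structure, using $O(n\log\sigma/k)$ bits. One predecessor search and a scan of at most $k$ keys count the keys up to $cn+i$. Subtract the number of occurrences of symbols smaller than $c$, which the first vector provides.

Rank takes time $O(k+\log(2+\log\sigma/\log w))$. The redundancy is $O(n+n\log\sigma/k)$, which is at most $r$ for large $C$ and $n$. ∎

### 4.3 Sparse matrices and graphs

Theorem 1 also applies to a sparse bit matrix that supports select along both rows and columns. Equivalently, it applies to a directed graph with sorted out-neighbour and in-neighbour queries.

**Corollary 12.** Let $N=d\sigma$ and $n=dN$, with $\sigma\ge2$. Suppose $N\times N$ Boolean matrices with $n$ ones are stored in $\log\binom{N^2}n+r$ bits. Supporting queries for the $j$-th one in any row and in any column requires
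$$\Omega\Big(\frac{\log\sigma}{r/n+\log(w+2)}\Big)\ \text{probes}.$$

*Proof.* Restrict to matrices made of $d^2$ permutation matrices of order $\sigma$. Row and column queries evaluate these permutations and their inverses. There are at least $(\sigma/e)^n$ such matrices, while $\sigma^n\le\binom{N^2}n\le(e\sigma)^n$. Apply (1) with redundancy at most $r+3n$. ∎

## 5. What remains open

Theorem 2 is a non-uniform cell-probe construction. It shows that the lower bound cannot be improved in that model, but we do not give a word-RAM implementation with the same redundancy. For strings, we do not determine the trade-off when $r$ is much smaller than $n$, or when only access and rank are required.
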